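\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\allowdisplaybreaks
\newcommand{\eps}{\epsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bj}{\mathbf j}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bN}{\mathbf N}
\newcommand{\bV}{\mathbf V}
\newcommand{\tv}{\tilde{\mathbf v}}
\newcommand{\tw}{\tilde{\mathbf w}}
\newcommand{\tq}{\tilde{\mathbf q}}
\newcommand{\D}{\mathbb D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
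\newcommand{\cY}{\mathcal Y}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dv}{div}

\title{On the sharp interface limit of the Cahn-Hilliard-Navier-Stokes model for two fluids with different densities and viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Cahn-Hilliard-Navier-Stokes model of Abels, Garcke and Gr\"un, with logarithmic potential and vanishing mobility, converges to the classical two-phase Navier-Stokes equations with surface tension. The result holds in two and three dimensions, for arbitrary density and viscosity ratios, and as long as the limit flow is smooth. For every weak solution with well-prepared data, the errors of the velocity in $L^2$ and of the phase function in $L^1$ are $O((\eps+M+\eps^3/M)^{1/2})$, where $\eps$ is the interfacial width and $M$ the mobility. If the interfacial area is not constant in time, convergence holds if and only if $\eps^3\ll M\ll1$. The main tool is a divergence-free corrector, linear in the phase function, which moves the kink of the limit velocity onto the diffuse interface.
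\end{abstract}

\section{Introduction}
This paper compares two descriptions of a two-phase incompressible flow. The first is the Cahn-Hilliard-Navier-Stokes system of Abels, Garcke and Gr\"un \cite{AGG}:
\begin{subequations}\label{model}
\begin{align}
\partial_t\phi+\bu\cdot\nabla\phi=M\Delta\mu\quad&\text{in }\Omega\times(0,T],\label{modelA}\\
\mu=-\eps\Delta\phi+\eps^{-1}W'(\phi)\quad&\text{in }\Omega\times(0,T],\label{modelB}\\
\partial_t(\rho(\phi)\bu)+\dv\big(\bu\otimes(\rho(\phi)\bu+\bJ)-2\nu(\phi)\D\bu\big)+\nabla p=\mu\nabla\phi\quad&\text{in }\Omega\times(0,T],\label{modelC}\\
\dv\bu=0\quad&\text{in }\Omega\times(0,T],\\
\partial_{\mathbf n}\phi=\partial_{\mathbf n}\mu=0,\quad\bu=\mathbf 0\quad&\text{on }\partial\Omega\times(0,T].
\end{align}
\end{subequations}
Here $\Omega\subset\mathbb R^d$, $d=2,3$, is a smooth bounded domain, $\eps>0$ is the interfacial width, $M>0$ is the mobility, and $W$ is a double-well potential with minima at $\pm1$. The density is $\rho(\phi)=\rho_0+\rho_1\phi$, the viscosity is $\nu(\phi)$, $\bJ=-\rho_1M\nabla\mu$, and $\D\bu$ is the symmetric gradient. For $\rho_1=0$ this is model H \cite{HH}. Smooth solutions obey the energy law
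\begin{equation}\label{energy}
\frac{d}{dt}\Big(\frac12\int_\Omega\rho(\phi)|\bu|^2+E_\eps(\phi)\Big)=-\int_\Omega\big(2\nu(\phi)|\D\bu|^2+M|\nabla\mu|^2\big),
\end{equation}
where $E_\eps(\phi)=\int_\Omega\{\frac\eps2|\nabla\phi|^2+\frac1\eps W(\phi)\}$.

The second description is the classical free boundary problem for two fluids that fill $\Omega^\pm(t)$ and are separated by a surface $\Gamma(t)$:
\begin{subequations}\label{sharp}
\begin{align}
\rho_\pm(\partial_t\bv+\bv\cdot\nabla\bv)-\dv(2\nu_\pm\D\bv)+\nabla p=0,\quad\dv\bv=0\quad&\text{in }\Omega^\pm(t),\\
[\bv]=0,\quad-[2\nu_\pm\D\bv-pI]\bN=\sigma\kappa\bN,\quad V_\Gamma=\bv\cdot\bN\quad&\text{on }\Gamma(t),\label{sharpB}\\
\bv=\mathbf 0\quad&\text{on }\partial\Omega.
\end{align}
\end{subequations}
Here $\rho_\pm=\rho(\pm1)$, $\nu_\pm=\nu(\pm1)$ and $\sigma=\int_{-1}^1\sqrt{2W}$. The unit normal $\bN$ points into $\Omega^+$, $\kappa$ and $V_\Gamma$ are the corresponding mean curvature and normal velocity, and $[\cdot]$ is the jump in the direction $\bN$.

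Efficient schemes for systems of the type \eqref{model} are available. Li and Shen \cite{LS} constructed linear, fully decoupled and unconditionally energy stable schemes for matched densities and viscosities, and proved first-order error estimates for fixed $\eps$ and $M$. Gao, Li and Li \cite{GLL} obtained finite element estimates whose constants are polynomial in $\eps^{-1}$. Such results compare a scheme with the phase-field model. In most simulations, however, $\eps$ and $M$ are numerical parameters and the flow of interest solves \eqref{sharp}, usually with a large contrast in density and viscosity. One therefore needs to know whether \eqref{model} approximates \eqref{sharp}, and how to choose $M$.

For $M=\eps^\alpha$, Jacqmin \cite{Jac} proposed $1\le\alpha<2$ and Magaletti et al.\ \cite{Mag} proposed $\alpha=2$. The computations of Demont, Stoter and van Brummelen \cite{DSB} point to the range $0<\alpha<3$. Rigorous results are more limited. Abels and Lengeler \cite{AL} proved that for $\alpha<1$ a subsequence converges to a generalized varifold solution, without a rate. For $\alpha>3$ they gave a radial example, driven by an inflow, whose limit violates the Young-Laplace law. For constant mobility the limit is a different, Mullins-Sekerka type problem; see Abels and Marquardt \cite{AM} for two-dimensional Stokes flow.

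More is known when \eqref{modelA} is replaced by an Allen-Cahn equation. Hensel and Liu \cite{HL} treated constant mobility by the relative energy method of Fischer, Laux and Simon \cite{FLS}. Abels, Fischer and Moser \cite{AFiM} obtained convergence to \eqref{sharp} for vanishing mobility. Both works assume equal densities and equal viscosities. Asymptotic expansions allow different viscosities with equal densities: Abels, Fei and Moser \cite{AFeM} reached \eqref{sharp} in this way in two dimensions, for short times and mobility $\sqrt\eps$; see \cite{AFLM} for the expansion method in three dimensions. We know of no theorem that gives convergence of \eqref{model} to the smooth solution of \eqref{sharp} for fluids of different densities and viscosities.

The viscosity contrast is the central obstacle. If $\nu_+\ne\nu_-$, then $\nabla\bv$ jumps across $\Gamma$. Displacing the interface by a distance $\delta$ changes the velocity gradient by $O(1)$ in a layer of volume $\delta$. This produces a term of size $\delta$ in the balance of a relative energy of size $\delta^2$, and the Gronwall argument fails. Fischer and Hensel \cite{FH} overcame this in their weak-strong uniqueness theorem for \eqref{sharp}, by adding to $\bv$ a compensating field built from mollified height functions of the perturbed interface. For \eqref{model} there is no sharp interface to parametrize, and the phase function is moved by diffusion as well as by the flow.

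This work has two purposes: (i) to prove, for arbitrary density and viscosity ratios and every weak solution with well-prepared data, that
\[
\sup_{0\le t\le T}\big(\|\bu-\bv\|_{L^2}+\|\phi-\chi\|_{L^1}\big)\le C\Big(\eps+M+\frac{\eps^3}{M}\Big)^{1/2},\qquad\chi=\pm1\ \text{ in }\Omega^\pm
\]
(Theorem \ref{thm:main}); and (ii) to show that $M\to0$ and $\eps^3/M\to0$ are necessary for convergence, even in the sense of distributions, unless the area of $\Gamma(t)$ is constant (Theorem \ref{thm:iff}).

The relative energy below follows \cite{FLS,HL}. The ideas of compensating the shear and of mollifying at the scale of the error come from \cite{FH}, and the idea of controlling the stretching of the interface by the dissipation comes from \cite{AFiM}. Our corrector differs from that of \cite{FH}: it is an explicit linear function of $\phi-\chi$, it uses no graph representation, and its Lipschitz norm is bounded without a logarithm. Its time derivative can therefore be read off from \eqref{modelA}, and the exponent in the error bound does not deteriorate with $T$.

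Section 2 fixes the assumptions and the relative energy. The corrector is constructed in Section 3. Section 4 contains the error estimate and Section 5 the necessity of the conditions on $M$. The estimate of the stretching term is proved in the appendix.

\section{Preliminaries}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $(\nabla\bv)_{ik}=\partial_kv_i$. Let $\bV=\{\bw\in H^1_0(\Omega)^d:\dv\bw=0\}$, on which $\|\nabla\bw\|^2=2\|\D\bw\|^2$. The notation $X\ls Y$, or $X=O(Y)$, means $|X|\le CY$, where $C$ depends only on $\Omega,T,W,\rho,\nu$ and the solution of \eqref{sharp}. In particular $C$ is independent of $\eps\le1$, of $M$, and of the parameter $\delta$ introduced below.

\subsection{Weak solutions}
Let $1<\Lambda<\infty$. We assume that $W\in C[-\Lambda,\Lambda]\cap C^\infty(-\Lambda,\Lambda)$ is even and that
\[
W(\pm1)=0,\qquad W>0\text{ elsewhere},\qquad W''(1)=k^2\ \ (k>0),\qquad W'>0\text{ on }(1,\Lambda).
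\]
On $[-\Lambda,\Lambda]$, the affine function $\rho$ is positive, and $\nu$ is positive and Lipschitz.

The main example is the Flory-Huggins potential $(1+c)\ln(1+c)+(1-c)\ln(1-c)-ac^2$, $a>1$, minus its minimum, written in the variable $\phi=\Lambda c$, where $1/\Lambda$ is its positive minimizer. Since $\Lambda\to1$ as $a\to\infty$, any positive values $\rho_\pm,\nu_\pm$ can be realized.

A \emph{weak solution} satisfies \eqref{model} in the usual weak sense, with
\begin{gather*}
\bu\in C_w([0,T];L^2)\cap L^2(0,T;\bV),\qquad\phi\in C_w([0,T];H^1)\cap L^2(0,T;H^2),\\
\mu\in L^2(0,T;H^1),\qquad W'(\phi)\in L^2(0,T;L^2),\qquad|\phi|<\Lambda\text{ a.e.}
\end{gather*}
It also satisfies \eqref{energy}, integrated over $(t_0,t)$, with ``$\le$'', for $t_0=0$ and almost every $t_0$, and all $t\ge t_0$. We call these $t_0$ \emph{admissible}. For the Flory-Huggins potential, weak solutions exist for all initial data of finite energy with $\phi(0)$ of mean value in $(-\Lambda,\Lambda)$ \cite{ADG}. For Lipschitz $\bw\in\bV$, \eqref{modelB} gives
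\begin{equation}\label{force}
(\mu\nabla\phi,\bw)=-(\phi\nabla\mu,\bw)=\eps(\nabla\phi\otimes\nabla\phi,\nabla\bw).
\end{equation}

\subsection{The limit flow}
We fix a \emph{smooth solution} of \eqref{sharp} on $[0,T]$. This means that $\Gamma(t)=\partial\Omega^+(t)$ is a smooth compact hypersurface in $\Omega$ depending smoothly on $t\in[0,T]$, that $\bv$ is Lipschitz on $\overline\Omega\times[0,T]$, and that $(\bv,p)$ is smooth in each phase up to $\Gamma$. See \cite{KPW} for local existence and regularity.

Let $s(x,t)$ be the signed distance to $\Gamma(t)$, positive in $\Omega^+$. Choose a small $\ell\in(0,1)$ such that $s$ is smooth on the closure of the tube $\cT=\{|s|<2\ell\}\Subset\Omega$. In $\cT$ we put $\bN=\nabla s$ and write $x=y+s\bN(y)$ with $y\in\Gamma$; the measures $dx$ and $dy\,ds$ are comparable. An integral $\int\cdots ds$ without limits is taken over $(-2\ell,2\ell)$ at fixed $y$, and $\nabla_y$ is the derivative at fixed $s$.

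Let $\eta=\eta(s)\in[0,1]$ be smooth, even and supported in $(-\ell,\ell)$, with $1-\eta$ comparable to $s^2$ on $\Omega$. Let $\vartheta=\vartheta(s)$ be smooth, odd and nondecreasing, equal to $s$ near $0$ and constant for $s\ge\ell$. Set
\[
\xi=\eta\bN,\qquad h=\tfrac\sigma2\dv\xi,\qquad\dot\bv=\partial_t\bv+\bv\cdot\nabla\bv.
\]
Since $\nabla\chi=2\bN\,dS_\Gamma$ and $h=-\sigma\kappa/2$ on $\Gamma$, we have $(\chi,h)=-\sigma|\Gamma|$, and \eqref{sharp} implies
\begin{equation}\label{sharpweak}
\partial_t\chi+\dv(\chi\bv)=0,\qquad(\rho(\chi)\dot\bv,\bw)+(2\nu(\chi)\D\bv,\D\bw)=(\chi\nabla h,\bw)\quad\forall\,\bw\in\bV.
\end{equation}

The tangential derivatives of $\bv$ are continuous across $\Gamma$. By incompressibility, so is $g=\bN\cdot(\D\bv)\bN$. By \eqref{sharpB}, so is the tangential traction $\ba=(I-\bN\otimes\bN)2\nu(\chi)(\D\bv)\bN$. We extend $g$ and $\ba$ from $\Gamma$ constantly along normals. Then in $\cT$
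\begin{equation}\label{Dv}
2\D\bv=2A+\frac{\ba\otimes\bN+\bN\otimes\ba}{\nu(\chi)}+O(|s|),\qquad A\text{ smooth and symmetric},\quad A\bN=g\bN.
\end{equation}
The function $\omega=(\partial_t+\bv\cdot\nabla)s=(\bv(x)-\bv(y))\cdot\bN$ is smooth on either side of $\Gamma$ and satisfies
\begin{equation}\label{omega}
\omega=O(|s|),\qquad\nabla\omega=g\bN+O(|s|).
\end{equation}

\subsection{The relative energy}
Let $b=\sqrt{2W}$ on $[-1,1]$ and $b=0$ outside, and let $\psi(\tau)=\int_0^\tau b$. The function $b$ is smooth on $[-1,1]$, with $b'(\pm1)=\mp k$. We abbreviate $b=b(\phi)$ and put
\[
f=\phi-\chi,\qquad f_0=\tfrac2\sigma\psi(\phi)-\chi,\qquad\gamma=\big|1-|\phi|\big|,\qquad\bq=\eps\nabla\phi-b\,\xi.
\]
Then $W(\phi)$ is comparable to $\gamma^2$. A Lipschitz function of $\phi$ that vanishes at $\pm1$ is $O(\gamma)$; in particular $f-f_0=O(\gamma)$. The error is measured by
\begin{equation}\label{relen}
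\cI_0=E_\eps(\phi)-(\xi,\nabla\psi(\phi)),\qquad\cI=\cI_0+(|f|,|\vartheta|),\qquad\cE=\tfrac12\|\bu-\bv\|^2+\cI.
\end{equation}
On $\Gamma$ we define
\[
e=\frac1\eps\int\big(|\bq|^2+s^2\gamma^2+\gamma^2\mathbf 1_{|\phi|>1}\big)ds,\qquad m_0=\int|f|\,ds,\qquad m_1=\int|s||f|\,ds.
\]
Finally, let $\hat\phi$ be the truncation of $\phi$ to $[-1,1]$, and let $q_0=\eps\partial_s\hat\phi-b$ in $\cT$.

\begin{lemma}\label{lem:coer}
For every $\phi\in H^1(\Omega)$ with $|\phi|\le\Lambda$,
\begin{gather}
\|\bq\|^2+\|q_0\|^2+\|s\gamma\|^2+\|\gamma\mathbf 1_{|\phi|>1}\|^2\ls\eps\cI,\qquad\|e\|_{L^1(\Gamma)}+\|sf\|^2\ls\cI,\label{c1}\\
\int\gamma\,ds\ls\eps+\sqrt{\eps e},\qquad\int\gamma^2ds\ls\eps(1+e),\label{c2}\\
\int|\nabla_yf_0|\,ds\ls\sqrt e+e,\qquad\int|s||\nabla_yf_0|\,ds\ls e,\label{c3}\\
\|m_0\|_{L^2(\Gamma)}^2\ls\cI,\qquad\|m_0\|^2_{L^4(\Gamma)}+\|m_1\|_{L^2(\Gamma)}\ls\cI+\eps.\label{c4}
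\end{gather}
\end{lemma}

\begin{proof}
Completing the square gives $\eps\cI_0=\int_\Omega\{\frac12|\bq|^2+W(\phi)-\frac12\eta^2b^2\}$. The function $q_0$ vanishes where $|\phi|\ge1$ and equals $\bN\cdot\bq-(1-\eta)b$ elsewhere, so $\int q_0^2ds\ls\eps e$. Since $f$ is bounded, \eqref{c1} follows.

For \eqref{c2}, integrate $b=\eps\partial_s\hat\phi-q_0$ and $b^2=\eps\partial_s\psi(\phi)-bq_0$ along a normal, and use $\gamma\ls b+\gamma\mathbf 1_{|\phi|>1}$. As $\xi$ is normal, $|\nabla_yf_0|\ls b|\bq|/\eps$, and the Cauchy-Schwarz inequality gives \eqref{c3}.

For any $R>0$ we have $m_0\ls R+m_1/R$, hence $m_0^2\ls m_1$. Also $\|m_1\|_{L^1(\Gamma)}\ls\cI$. It remains to bound $m_1$ in $L^2$. We have $m_1=\int|s||f_0|ds+O(\sqrt{\eps e})$. By \eqref{c3}, the function $\int|s||f_0|ds$ has $W^{1,1}(\Gamma)$ norm $O(\cI+\sqrt{\eps\cI})$. Since $\dim\Gamma\le2$, $W^{1,1}(\Gamma)$ embeds in $L^2(\Gamma)$.
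\end{proof}

For $\bw\in H^1_0(\Omega)^d$ put $\bw^\sharp(y)=\sup_{|s|<2\ell}|\bw|$. From $(\bw^\sharp)^4\ls\int(|\bw|^4+|\bw|^3|\partial_s\bw|)ds$ and $H^1\subset L^6$ we get
\begin{equation}\label{sharpnorm}
\|\bw^\sharp\|_{L^4(\Gamma)}\ls\|\nabla\bw\|.
\end{equation}
Using Lemma \ref{lem:coer} in $\cT$, and $|s|\ge2\ell$ outside, we obtain
\begin{equation}\label{c5}
\|\gamma\|_{L^1}\ls\eps+\sqrt{\eps\cI},\quad\|\gamma\|^2\ls\eps(1+\cI),\quad\|f\|_{L^1}\ls\sqrt\cI,\quad(|f|,|\bw|)\ls\sqrt\cI\,\|\nabla\bw\|.
\end{equation}
Moreover $\cI_0=E_\eps(\phi)+(\psi(\phi),\dv\xi)$, $\psi(\phi)=\frac\sigma2\phi+O(\gamma)$ and $|f||\vartheta|=-f\vartheta+O(\gamma)$. Therefore
\begin{equation}\label{lin}
E_\eps(\phi)+(\phi,h)-(f,\vartheta)=\cI+O(\eps+\sqrt{\eps\cI}),\qquad E_\eps(\phi)-\sigma|\Gamma|=O(\eps+\cI+\sqrt\cI).
\end{equation}

\section{The corrected velocity}
By \eqref{Dv}, the shear rate of the limit flow contains the term $\ba/\nu(\chi)$. In the diffuse flow the same traction acts on a fluid of viscosity $\nu(\phi)$. We therefore look for a small divergence-free field $\bz$ with
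\[
\nabla\bz\approx c_\nu f\,\ba\otimes\bN,\qquad c_\nu=\tfrac12\big(\nu_+^{-1}-\nu_-^{-1}\big).
\]
The construction depends on a length $\delta\in(0,\ell]$, which will be comparable to the error.

\subsection{Construction}
Cover $\Gamma(0)$ by finitely many charts, smooth on the closures of bounded sets $O_j\subset\mathbb R^{d-1}$, and take a subordinate partition of unity $\{p_j\}$. We assume $\ell$ so small that the $4\ell$-neighborhood of $\operatorname{supp}p_j$ lies in $O_j$. Transporting the charts by the flow of $\bv|_\Gamma$ gives parametrizations $x_j(y,t)$ of pieces of $\Gamma(t)$. From now on $y$ also denotes the chart variable. Put
\[
X(y,s,t)=x_j(y,t)+s\bN(x_j(y,t),t),\qquad\beta=|\det D_{(y,s)}X|.
\]
The columns of $D_yX$ span $\bN^\perp$. The velocity of these coordinates, $\bv_X=\partial_tX$, is a smooth field on $\cT$ with $\bv-\bv_X=O(|s|)$.

For a kernel $K$ on $\mathbb R^{d-1}$ let $K_r(y)=r^{1-d}K(y/r)$. Convolution $*$ acts on $y$ only. Fix a smooth mollifier $K\ge0$ supported in the unit ball, and a smooth cutoff $\bar\eta(s)$ supported in $(-2\ell,2\ell)$ and equal to $1$ on $[-\ell,\ell]$. In the $j$th chart define the $\mathbb R^{d-1}$-valued functions
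\begin{gather}
\alpha_j=c_\nu p_j\eta\beta\,(D_yX)^{-1}\ba,\qquad F_1=\int_{-2\ell}^s\alpha_jf\,ds',\qquad F_2=\int_0^sF_1\,ds',\label{F12}\\
G(\cdot,s)=\bar\eta(s)\,K_{r(s)}*F_2(\cdot,s),\qquad r(s)=\sqrt{\delta^2+s^2}.\label{G}
\end{gather}
The corrector is
\begin{equation}\label{z}
\bz=\sum_j\bz_j,\qquad\bz_j=\beta^{-1}\big(D_yX\,\partial_sG-(\dv_yG)\,\bN\big).
\end{equation}
Each $\bz_j$ is the Piola transform of the divergence-free field $(\partial_sG,-\dv_yG)$. Hence $\dv\bz=0$, and $\bz$ has compact support in $\cT$. We set
\[
\tv=\bv+\bz,\qquad\bw=\bu-\bv,\qquad\tw=\bu-\tv.
\]

\subsection{Estimates in space}
Let $\cA_r$ denote averaging over balls of radius $r$ in $\mathbb R^{d-1}$. Put $\Theta=\delta+\sqrt e+e+m_0$ on $O_j$. Extend $\Theta$ and $m_0$ by zero, and define
\[
\Theta^*=\sup_{r\ge\delta}\cA_r\Theta,\qquad m_0^*=\sup_{r\ge\delta}\cA_rm_0\le\Theta^*.
\]
We use the same symbols for the sums of these functions over all charts, regarded as functions on $\Gamma$.

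\begin{lemma}\label{lem:moll}
Assume $\eps\le\delta^2$ and $\cI\le\delta^2$. Then
\begin{equation}\label{max}
\|\Theta^*\|_{L^2(\Gamma)}+\|m_0^*\|_{L^4(\Gamma)}\ls\delta,\qquad\Theta^*\ls1.
\end{equation}
Let $\alpha$ be a fixed smooth function supported in $\operatorname{supp}p_j\times[-\ell,\ell]$, and let $\tilde K$ be a fixed smooth kernel supported in the unit ball. Then
\begin{align}
\int\big|\nabla_y\tilde K_r*(\alpha f)\big|\,ds&\ls\Theta^*&&\text{for every constant }r\ge\delta,\label{key}\\
\|\alpha f-K_r*(\alpha f)\|&\ls\delta&&\text{for }r=\delta\text{ and for }r=r(s).\label{approx}
\end{align}
\end{lemma}

\begin{proof}
By Young's convolution inequality and $d\le3$,
\[
\|\cA_\delta\Theta\|_{L^2}\ls\delta+\sqrt\cI+\delta^{-(d-1)/2}\|e\|_{L^1}\ls\delta.
\]
For $r\ge\delta$ we have $\cA_r\Theta\ls\cA_{2r}\cA_\delta\Theta$. The Hardy-Littlewood maximal theorem gives $\|\Theta^*\|_{L^2}\ls\delta$, and the Cauchy-Schwarz inequality gives $\Theta^*\ls\delta^{-(d-1)/2}\delta\le1$. The bound for $m_0^*$ follows from \eqref{c4} and the maximal theorem in $L^4$.

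Split $\alpha f=\alpha f_0+\alpha(f-f_0)$. In \eqref{key}, let the derivative act on $\alpha f_0$ in the first part and on the kernel in the second. By \eqref{c2} and \eqref{c3}, the left side is at most a constant times
\[
\cA_r\Big(\int(|f_0|+|\nabla_yf_0|)\,ds+\frac1\delta\int\gamma\,ds\Big)\ls\cA_r\Theta.
\]
In \eqref{approx}, the second part contributes $O(\|\gamma\|)=O(\delta)$. The first part is bounded, so
\[
\|\alpha f_0-K_r*(\alpha f_0)\|^2\ls\|\alpha f_0-K_r*(\alpha f_0)\|_{L^1}\ls\iint(\delta+|s|)\big(|f_0|+|\nabla_yf_0|\big)\,ds\,dy\ls\delta^2,
\]
by Lemma \ref{lem:coer} and \eqref{c5}.
\end{proof}

\begin{lemma}\label{lem:z}
The field $\bz$ is Lipschitz in $x$, uniformly in $t$, and
\begin{equation}\label{z0}
|\bz|\ls m_0^*,\qquad\|\bz\|^2\ls\cI.
\end{equation}
If $\eps\le\delta^2$ and $\cI\le\delta^2$, then also
\begin{equation}\label{z1}
|\nabla_y\bz|+|\nabla(\bz\cdot\bN)|\ls\Theta^*,\qquad\|\nabla\bz\|_{L^\infty}\ls1,\qquad\|\nabla\bz-c_\nu\eta f\,\ba\otimes\bN\|\ls\delta.
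\end{equation}
\end{lemma}

\begin{proof}
Let $G^0=K_r*F_2$ with $r=r(s)$. Note that $|r'|\le1$, $|r''|\le1/r$ and $|s|\le r$. We have
\begin{align}
\partial_sG^0&=K_r*F_1+r'\partial_rK_r*F_2,\qquad\nabla_yG^0=\nabla_yK_r*F_2,\label{dG}\\
\partial_s^2G^0&=K_r*(\alpha_jf)+2r'\partial_rK_r*F_1+\big(r''\partial_rK_r+r'^2\partial_r^2K_r\big)*F_2.\notag
\end{align}
Since $|F_1|\ls m_0$ and $|F_2|\ls r\,m_0$, we get $|G^0|+|\nabla G^0|\ls m_0^*$. This gives \eqref{z0}, by the maximal theorem and \eqref{c4}. Putting all $y$-derivatives on the kernels shows that $\nabla^2G$ is bounded, with a bound depending on $\delta$.

For \eqref{z1}, observe that $\partial_rK_r=\dv_yL_r$ with $L(y)=-yK(y)$. Thus $\partial_rK_r$ and $\nabla_yK_r$ are sums of kernels of the form $\partial_{y_i}\tilde K_r$. The kernels $r''\partial_rK_r$, $\partial_r^2K_r$, $\nabla_y\partial_rK_r$ and $\nabla_y^2K_r$ are such sums multiplied by $O(1/r)$. By \eqref{F12} and \eqref{key}, applied with the constant $r=r(s)$,
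\[
|\nabla_y\tilde K_r*F_1(\cdot,s)|\ls\Theta^*,\qquad|\nabla_y\tilde K_r*F_2(\cdot,s)|\ls|s|\,\Theta^*.
\]
The terms containing derivatives of $\bar\eta$ are $O(m_0^*)$. Hence
\[
|\partial_s^2G-K_r*(\alpha_jf)|+|\nabla_y\nabla G|\ls\Theta^*.
\]
As $\bz_j\cdot\bN=-\beta^{-1}\dv_yG$, the first bound in \eqref{z1} follows. Furthermore,
\[
\nabla\bz_j=\beta^{-1}\big(D_yX\,K_r*(\alpha_jf)\big)\otimes\bN+O(\Theta^*).
\]
This is bounded, by \eqref{max}. The last bound in \eqref{z1} follows from \eqref{approx} and $\sum_j\beta^{-1}D_yX\alpha_j=c_\nu\eta\,\ba$.
\end{proof}

\subsection{The estimate in time}
\begin{lemma}\label{lem:zt}
For a weak solution of \eqref{model} we have $\partial_t\bz\in L^2(0,T;L^2)$. If $\eps+M\le\delta^2$, then at almost every time at which $\cI\le\delta^2$,
\begin{equation}\label{zt}
\|\partial_t\bz+\bv\cdot\nabla\bz\|\ls\delta+\|\nabla\tw\|+\sqrt M\|\nabla\mu\|.
\end{equation}
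\end{lemma}

\begin{proof}
Let $\partial_t^X=\partial_t+\bv_X\cdot\nabla$ be the time derivative at fixed $(y,s)$. By \eqref{modelA} and \eqref{sharpweak}, in the sense of distributions,
\[
\partial_t^Xf=-\dv\bj-f\dv\bv_X,\qquad\bj=\chi\bw+\bj',\qquad\bj'=(\bv-\bv_X)f+f\bw-M\nabla\mu.
\]
For a vector $\bj$, write $(D_{(y,s)}X)^{-1}\bj=(\bj_y,\bj_s)$. Multiply by $\alpha_j$ and integrate in $s$. Since $\alpha_j$ vanishes near $s=-2\ell$, we obtain $\partial_t^XF_1=P_1+\dv_yP_2$, where
\begin{align*}
P_1&=-\alpha_j\bj_s-\int_{-2\ell}^s\chi\dv_y(\alpha_j\otimes\bw_y)\,ds'+O\Big(m_0+\int|\bj|\,ds\Big),\\
P_2&=-\int_{-2\ell}^s\alpha_j\otimes\bj'_y\,ds'.
\end{align*}
Here we used that $\chi$ does not depend on $y$. Both $P_1$ and $P_2$ are square integrable in space and time.

By \eqref{dG}, $\partial_t^X\nabla G$ is a sum of bounded multiples of $K_r*\partial_t^XF_1$ and of terms
\[
\frac1r\,\tilde K_r*\int_0^s\partial_t^XF_1\,ds'.
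\]
We move $\dv_y$ onto the kernels, at the cost of a factor $1/r\le1/\delta$. Young's inequality in $y$ and Hardy's inequality in $s$ then give
\begin{equation}\label{Gt}
\|\partial_t^X\nabla G\|\ls\|P_1\|+\delta^{-1}\|P_2\|.
\end{equation}
Since $|\partial_t^X\bz_j|\ls|\nabla G|+|\partial_t^X\nabla G|$, the first assertion follows.

Now let $\cI\le\delta^2$, and write $\bw=\tw+\bz$. Only $\bw$ and $\nabla_y\bw$ occur in $P_1$, not $\partial_s\bw$. So Lemmas \ref{lem:coer}, \ref{lem:moll} and \ref{lem:z} give
\[
\|P_1\|\ls\delta+\|\nabla\tw\|+M\|\nabla\mu\|.
\]
Next, $|P_2|\ls m_1+(\tw^\sharp+m_0^*)m_0+M\int|\nabla\mu|\,ds$. By \eqref{c4}, \eqref{sharpnorm} and \eqref{max},
\[
\|P_2\|\ls\delta^2+\delta\|\nabla\tw\|+M\|\nabla\mu\|.
\]
As $M\le\delta\sqrt M$, \eqref{Gt} shows that $\partial_t^X\bz$ obeys the bound in \eqref{zt}. Finally $\|(\bv-\bv_X)\cdot\nabla\bz\|\ls\|s\nabla\bz\|\ls\delta$, by \eqref{z1} and \eqref{c1}.
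\end{proof}

\section{Error estimates}
We apply a relative energy argument to the corrected velocity $\tv$. Define
\[
\cF=\frac12\int_\Omega\rho(\phi)|\tw|^2+E_\eps(\phi)+(\phi,h)-(f,\vartheta).
\]
By \eqref{lin} and \eqref{z0}, there is a constant $C_0$, independent of $\delta$, such that
\begin{equation}\label{equiv}
\cE\ls\cF+C_0\eps\ls\cE+\eps.
\end{equation}
For a Lipschitz field $\tv\in\bV$ put
\[
\cS[\tv]=(\phi,\partial_th+\tv\cdot\nabla h)-\eps(\nabla\phi\otimes\nabla\phi,\nabla\tv).
\]

\begin{lemma}\label{lem:rel}
For admissible $t_0$ and $t\ge t_0$,
\begin{equation}\label{rel}
\cF(t)+\int_{t_0}^t\big(2\|\sqrt{\nu(\phi)}\,\D\tw\|^2+M\|\nabla\mu\|^2\big)\le\cF(t_0)+\int_{t_0}^t\big(R_1+R_2+R_3+\cS[\tv]\big),
\end{equation}
where the integrands are integrable in time and
\begin{align*}
R_1&=-\big(\rho_1f\dot\bv+\rho(\phi)(\partial_t\bz+\bv\cdot\nabla\bz)+(\rho(\phi)\bw+\bJ)\cdot\nabla\tv,\ \tw\big),\\
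R_2&=-2\big(\nu(\phi)\D\tv-\nu(\chi)\D\bv,\ \D\tw\big),\\
R_3&=(f\nabla h,\tw)-(f\nabla\vartheta,\tw+\bz)-(f,\partial_t\vartheta+\bv\cdot\nabla\vartheta)-M(\nabla\mu,\nabla(h-\vartheta)).
\end{align*}
\end{lemma}

\begin{proof}
Write $\rho=\rho(\phi)$. By Lemmas \ref{lem:z} and \ref{lem:zt}, $\tv\in L^\infty(0,T;W^{1,\infty})\cap H^1(0,T;L^2)$. All stresses in \eqref{modelC} and \eqref{force} lie in $L^{5/4}(\Omega\times(0,T))$, so by density $\tv$ may be used as a test function. By \eqref{modelA}, $\partial_t\rho+\dv(\rho\bu+\bJ)=0$, and we test this with $\frac12|\tv|^2$. The results are
\begin{align*}
\frac d{dt}(\rho\bu,\tv)&=(\rho\,\partial_t\tv+(\rho\bu+\bJ)\cdot\nabla\tv,\bu)-(2\nu(\phi)\D\bu,\D\tv)+\eps(\nabla\phi\otimes\nabla\phi,\nabla\tv),\\
\frac12\frac d{dt}(\rho\tv,\tv)&=(\rho\,\partial_t\tv+(\rho\bu+\bJ)\cdot\nabla\tv,\tv).
\end{align*}
Since $\vartheta=0$ on $\Gamma$, we have $(\chi,\bw\cdot\nabla\vartheta)=0$. Hence \eqref{modelA} and \eqref{sharpweak} give
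\begin{align*}
\frac d{dt}(\phi,h)&=(\phi,\partial_th+\tv\cdot\nabla h)+(\phi\nabla h,\tw)-M(\nabla\mu,\nabla h),\\
\frac d{dt}(f,\vartheta)&=(f,\partial_t\vartheta+\bu\cdot\nabla\vartheta)-M(\nabla\mu,\nabla\vartheta).
\end{align*}
Expand $|\tw|^2$ in $\cF$ and combine these four identities with the energy inequality. Then add to the right side the quantity $(\rho(\chi)\dot\bv,\tw)+(2\nu(\chi)\D\bv,\D\tw)-(\chi\nabla h,\tw)$, which is zero by \eqref{sharpweak}. This gives \eqref{rel}.
\end{proof}

The corrector was designed for the next estimate.

\begin{lemma}\label{lem:visc}
If $\eps\le\delta^2$ and $\cI\le\delta^2$, then $|R_2|\ls\delta\|\nabla\tw\|$.
\end{lemma}

\begin{proof}
Call a term negligible if its $L^2$ norm is $O(\delta)$. By \eqref{c1} and \eqref{c5}, terms of size $O(|s||f|)$ or $O(\gamma)$ are negligible. This covers $\nu(\phi)\D\tv-\nu(\chi)\D\bv$ outside $\cT$, where $\bz=0$. In $\cT$, by \eqref{Dv} and \eqref{z1}, the tensor $2\nu(\phi)\D\tv-2\nu(\chi)\D\bv$ equals, up to negligible terms,
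\[
2\big(\nu(\phi)-\nu(\chi)\big)A+\Big\{\nu(\phi)\Big(\frac1{\nu(\chi)}+c_\nu f\Big)-1\Big\}(\ba\otimes\bN+\bN\otimes\ba).
\]
Now $1/\nu(\chi)+c_\nu f=\frac12(\nu_+^{-1}+\nu_-^{-1})+c_\nu\phi$. So the expression in braces is a Lipschitz function of $\phi$ that vanishes at $\pm1$, and it is negligible. Similarly $\nu(\phi)-\nu(\chi)=\frac12(\nu_+-\nu_-)f+O(\gamma)$. Therefore
\[
R_2=-(\nu_+-\nu_-)(\eta fA,\nabla\tw)+O(\delta\|\nabla\tw\|).
\]
Since $\dv\tw=0$, we may replace $A$ by $A-gI$, which annihilates $\bN$. Then only tangential derivatives of $\tw$ occur. Using the partition of unity, the remaining term is a finite sum of integrals $\iint\alpha f\,\partial_{y_i}\tilde w_l\,dy\,ds$, with $\alpha$ as in Lemma \ref{lem:moll}. By \eqref{approx}, replacing $\alpha f$ by $K_\delta*(\alpha f)$ costs $O(\delta\|\nabla\tw\|)$. We then integrate by parts in $y$ and use \eqref{key}, \eqref{max} and \eqref{sharpnorm}:
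\[
\Big|\iint\partial_{y_i}K_\delta*(\alpha f)\,\tilde w_l\,dy\,ds\Big|\ls\int_\Gamma\Theta^*\,\tw^\sharp\ls\delta\|\nabla\tw\|.\qedhere
\]
\end{proof}

The capillary term $\cS$ contains one contribution that is linear in $\bq$. It describes how the flow stretches the profile of $\phi$. The following bound for it is proved in the appendix.

\begin{lemma}\label{lem:stretch}
Let $\eps$ be sufficiently small. At almost every time at which $\cI\le1$,
\[
\eps^{-1}\big|(\eta g\,b,\bN\cdot\bq)\big|\ls\cI+\eps+\eps^{3/2}\|\nabla\mu\|.
\]
\end{lemma}

\begin{lemma}\label{lem:cap}
Let $\tv\in\bV$ be Lipschitz with $|\tv|\ls1$, and put $\tilde\omega=(\partial_t+\tv\cdot\nabla)s$. Then
\begin{equation}\label{Sid}
\cS[\tv]=-\frac1\eps\int_\Omega\big\{b^2\eta\eta'\tilde\omega+b\,\nabla(\eta\tilde\omega)\cdot\bq+\bq\otimes\bq:\nabla\tv\big\}+O(\eps+\cI).
\end{equation}
If $\tv=\bv+\bz$, $\eps\le\delta^2$ is sufficiently small and $\cI\le\delta^2$, then $|\cS[\tv]|\ls\delta^2+\eps^{3/2}\|\nabla\mu\|$.
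\end{lemma}

\begin{proof}
In the first term of $\cS$ we replace $\frac\sigma2\phi$ by $\psi(\phi)$, with an error $O(\|\gamma\|_{L^1})=O(\eps+\cI)$. Because $\dv\tv=0$,
\[
(\partial_t+\tv\cdot\nabla)\dv\xi=\dv Y,\qquad Y=\partial_t\xi+(\tv\cdot\nabla)\xi-(\xi\cdot\nabla)\tv.
\]
Thus $\cS[\tv]=-(b\nabla\phi,Y)-\eps(\nabla\phi\otimes\nabla\phi,\nabla\tv)+O(\eps+\cI)$. Insert $\eps\nabla\phi=b\xi+\bq$. Since $\xi$ is the gradient of a function of $s$,
\[
\xi\cdot Y+\xi\otimes\xi:\nabla\tv=\eta\eta'\tilde\omega,\qquad Y+2(\D\tv)\xi=\partial_t\xi+\nabla(\tv\cdot\xi)=\nabla(\eta\tilde\omega).
\]
This proves \eqref{Sid}.

For $\tv=\bv+\bz$ we have $\tilde\omega=\omega+\bz\cdot\bN$. By \eqref{omega}, \eqref{z0}, \eqref{z1} and $|\eta'|\ls|s|$,
\[
\eta\eta'\tilde\omega=O(s^2+(\Theta^*)^2),\qquad\nabla(\eta\tilde\omega)=\eta g\bN+O(|s|+\Theta^*),\qquad\nabla\tv=O(1).
\]
By \eqref{c2} and \eqref{max},
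\[
\frac1\eps\int_{\cT}b^2(\Theta^*)^2\ls\int_\Gamma(\Theta^*)^2(1+e)\ls\delta^2.
\]
Together with \eqref{c1} this gives $\cS[\tv]=-\eps^{-1}(\eta gb,\bN\cdot\bq)+O(\delta^2)$. Lemma \ref{lem:stretch} completes the proof.
\end{proof}

These lemmas yield the main result.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, let $W,\rho,\nu$ be as in Section 2.1, and let $(\bv,\Gamma)$ be a smooth solution of \eqref{sharp} on $[0,T]$. There are $\delta_*,C>0$ with the following property. For all $\eps,M>0$ and every weak solution of \eqref{model} with
\[
\delta_0:=\Big(\cE(0)+\eps+M+\frac{\eps^3}M\Big)^{1/2}\le\delta_*,
\]
we have
\begin{equation}\label{main1}
\sup_{[0,T]}\cE+\int_0^T\Big(M\|\nabla\mu\|^2+\big\|\nabla(\bu-\bv)-c_\nu\eta(\phi-\chi)\,\ba\otimes\bN\big\|^2\Big)\le C\delta_0^2.
\end{equation}
In particular,
\begin{equation}\label{main2}
\sup_{[0,T]}\Big(\|\bu-\bv\|+\|\phi-\chi\|_{L^1}+\big|E_\eps(\phi)-\sigma|\Gamma|\big|\Big)+\int_0^T\|\nabla(\bu-\bv)\|^2\le C\delta_0.
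\end{equation}
\end{theorem}

\begin{proof}
Let $\delta_0\le\delta\le\ell$, and consider a time at which $\cE\le\delta^2$. Then $\|\bw\|+\|\tw\|\ls\delta$. Put $\mathcal N=\|\nabla\tw\|+\sqrt M\|\nabla\mu\|$.

By \eqref{c5}, \eqref{z1} and Lemma \ref{lem:zt}, $|R_1|\ls\delta(\delta+\mathcal N)$. The same bound holds for $R_3$, because $\partial_t\vartheta+\bv\cdot\nabla\vartheta=O(|\vartheta|)$, $M\le\delta\sqrt M$, and $(|f|,|\bz|)\ls\int_\Gamma m_0m_0^*\ls\delta^2$. It holds for $R_2$ by Lemma \ref{lem:visc}, and for $\cS[\tv]$ by Lemma \ref{lem:cap} and $\eps^{3/2}\le\delta\sqrt M$.

Let $\mathcal Q$ be the integrand on the left of \eqref{rel}; it is comparable to $\mathcal N^2$. Young's inequality gives
\begin{equation}\label{Rbound}
\mathcal R:=\big(R_1+R_2+R_3+\cS[\tv]-\tfrac12\mathcal Q\big)_+\le C_1\delta^2\qquad\text{a.e. on }\{t:\cE(t)\le\delta^2\}.
\end{equation}
By \eqref{equiv} and \eqref{rel}, there is $C_2\ge1$ such that, for admissible $t_0$ and all $t\ge t_0$,
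\[
\cE(t)+\int_{t_0}^t\mathcal Q\le\mathcal H(t):=C_2\Big(\cE(t_0)+\delta_0^2+\int_{t_0}^t\mathcal R\Big).
\]
Neither $C_1$ nor $C_2$ depends on $\delta$.

Choose $\delta^2=2C_2(\cE(t_0)+\delta_0^2)$, and suppose that $\delta\le\ell$. The function $\mathcal H$ is absolutely continuous and $\mathcal H(t_0)=\delta^2/2$. By \eqref{Rbound}, $\mathcal H'\le C_1C_2\delta^2$ as long as $\mathcal H\le\delta^2$. With $\tau_0=1/(2C_1C_2)$ we conclude that
\[
\cE(t)+\int_{t_0}^t\mathcal Q\le2C_2\big(\cE(t_0)+\delta_0^2\big)\qquad\text{for }t_0\le t\le\min(t_0+\tau_0,T).
\]
Start at $t_0=0$, and restart at an admissible time in $[t_0+\tau_0/2,t_0+\tau_0]$ with a new $\delta$. At most $2T/\tau_0+1$ steps are needed, and in all of them $\delta\ls\delta_0$. So the condition $\delta\le\ell$ holds throughout if $\delta_*$ is small.

Since $\nabla(\bu-\bv)=\nabla\tw+\nabla\bz$, the last bound in \eqref{z1} gives \eqref{main1}. Then \eqref{main2} follows from \eqref{c5}, \eqref{lin} and $\|f\|^2\ls\|f\|_{L^1}$.
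\end{proof}

\begin{rem}\upshape
Well-prepared data exist. Let $\theta'=b(\theta)$, $\theta(0)=0$, and take $\phi(0)=\theta(s(\cdot,0)/\eps)$ and $\bu(0)=\bv(0)$. Then $\cI_0=\eps^{-1}\int_\Omega(1-\eta)b^2$, and the exponential decay of $1-|\theta|$ gives $\cE(0)\ls\eps^2$. For $M=\eps^\alpha$ with $0<\alpha<3$, the right side of \eqref{main2} is then $O(\eps^{\min(1,\alpha,3-\alpha)/2})$.
\end{rem}

\begin{rem}\upshape
The singularity of the logarithmic potential serves only to provide solutions with $|\phi|<\Lambda$. For the quartic potential used in \cite{LS}, the theorem applies to solutions that satisfy such a bound; we do not prove that they do.
\end{rem}

\section{The range of admissible mobilities}
\begin{theorem}\label{thm:iff}
In the setting of Theorem \ref{thm:main}, assume that $|\Gamma(t)|$ is not constant on $[0,T]$. Consider a sequence of weak solutions with $\eps\to0$, arbitrary mobilities $M=M_\eps>0$, and $\cE(0)\to0$. Then $(\bu,\phi)\to(\bv,\chi)$ in the sense of distributions on $\Omega\times(0,T)$ if and only if
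\[
M\to0\qquad\text{and}\qquad\eps^3/M\to0.
\]
\end{theorem}

\begin{proof}
Sufficiency is Theorem \ref{thm:main}. For necessity, put $\cD(t)=M\int_0^t\|\nabla\mu\|^2$. By \eqref{lin}, the initial energies converge to $\frac12\int\rho(\chi)|\bv|^2+\sigma|\Gamma|$ at $t=0$. So the energies are bounded, and $\cI\ls1$.

\smallskip\noindent{\bf Step 1.} We bound the change of area in two ways. Take $B\in C_c^\infty(-1,1)$ with $\int B=1$, and let $B_1$ be its primitive with $B_1(\pm1)=\pm\frac12$. Using $b=\eps\,\xi\cdot\nabla\phi-\xi\cdot\bq+(1-\eta^2)b$, \eqref{c1} and \eqref{c5}, we find
\[
\frac1\eps\int_\Omega(bB)(\phi)=-(B_1(\phi),\dv\xi)+O(\sqrt\cI)=|\Gamma|+O(\sqrt\cI).
\]
By \eqref{modelA} and the chain rule, $\frac d{dt}\int(bB)(\phi)=-M((bB)''(\phi)\nabla\phi,\nabla\mu)$. Since $\|\nabla\phi\|\ls\eps^{-1/2}$,
\begin{equation}\label{low1}
\big||\Gamma(t)|-|\Gamma(0)|\big|\ls\big(M\cD(t)/\eps^3\big)^{1/2}+\sqrt{\cI(0)}+\sqrt{\cI(t)}.
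\end{equation}
Next, \eqref{Sid} and the Cauchy-Schwarz inequality give $|\cS[\bv]|\ls\eps+\sqrt\cI$. By \eqref{force}, \eqref{c5} and $(\chi,h)=-\sigma|\Gamma|$, we also have
\[
\cS[\bv]=-\sigma\frac d{dt}|\Gamma|+O\big(\sqrt\cI+\|\nabla\mu\|\big).
\]
Hence
\begin{equation}\label{low2}
\big||\Gamma(t)|-|\Gamma(0)|\big|\ls\big(\cD(t)/M\big)^{1/2}+\eps+\int_0^t\sqrt\cI.
\end{equation}

\noindent{\bf Step 2.} Assume convergence in distributions. Since $\|\gamma\|^2\ls\eps$ and $|\chi|=1$, $\phi\to\chi$ strongly in $L^2(\Omega\times(0,T))$. Consequently $\sqrt{\rho(\phi)}\,\bu$ and $\sqrt{\nu(\phi)}\,\D\bu$ converge weakly in that space to $\sqrt{\rho(\chi)}\,\bv$ and $\sqrt{\nu(\chi)}\,\D\bv$. Moreover $E_\eps(\phi)-\cI_0\to\sigma|\Gamma|$ in $L^1(0,T)$.

Testing \eqref{sharpweak} with $\bv$ shows that
\[
\frac12\int_\Omega\rho(\chi)|\bv|^2+\sigma|\Gamma(t)|+\int_0^t\!\!\int_\Omega2\nu(\chi)|\D\bv|^2
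\]
is constant in $t$. Subtract this from the energy inequality with $t_0=0$ and integrate over $(0,T)$. Weak lower semicontinuity gives $\int_0^T(\cI_0+\cD)\to0$. Hence $\int_0^T(\cI+\cD)\to0$.

Every subsequence therefore has a further subsequence along which $\cI(t)+\cD(t)\to0$ for almost every $t$. Choose such a $t$ with $|\Gamma(t)|\ne|\Gamma(0)|$. Then \eqref{low1} forces $M/\eps^3\to\infty$, and \eqref{low2} forces $M\to0$.
\end{proof}

\begin{rem}\upshape
If the area is not constant and $\delta_0$ is small, \eqref{main1}, \eqref{low1} and \eqref{low2} give $\cD(T)\ge c(M+\eps^3/M)$ with $c>0$. So neither $M$ nor $\eps^3/M$ can be removed from \eqref{main1}. If $\cE(0)\ls\eps$, that estimate has the exact order for $M\ge\eps$ and for $M\le\eps^2$.
\end{rem}

\section{Concluding remarks}
Simulations of immiscible fluids by \eqref{model} rest on the expectation that the model approximates \eqref{sharp}. We have proved this for fluids of different densities and viscosities in two and three dimensions, with an explicit rate, and have identified $\eps^3\ll M\ll1$ as the exact range of mobilities. The bound is smallest for $\eps^2\le M\le\eps$, which contains the choices proposed in \cite{Jac,Mag}.

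Several questions remain. We do not claim that the rate in \eqref{main2} is optimal for the velocity or the position of the interface; the computations in \cite{DSB} suggest first order in $\eps$ for a suitable mobility. The analysis ends when the limit flow ceases to be smooth, and it does not cover contact lines or degenerate mobilities. Finally, we have studied the modeling error only. Bounds that are uniform in $\eps$ for decoupled schemes such as those of \cite{LS} are not addressed here.

\appendix
\section{Estimate of the stretching term}
We prove Lemma \ref{lem:stretch}. Time is fixed and only \eqref{modelB} is used. We write $g$ for $\eta g$, a smooth function that vanishes for $|s|\ge\ell$, and set $\cY=\cI+\eps+\eps^{3/2}\|\nabla\mu\|$. Since $\cI\le1$, we have $\|\gamma\|\ls\sqrt\eps$.

Let $\tilde b(\tau)=b(\tau)$ for $|\tau|\le1$ and $\tilde b(\tau)=-k(|\tau|-1)$ otherwise. Then $\tilde b'(\phi)=b'(\hat\phi)$, which we abbreviate to $b'$. The function $W_1=W'-\tilde b\tilde b'$ vanishes on $[-1,1]$, and it is $O((|\tau|-1)^2)$ on compact subsets of $(-\Lambda,\Lambda)$. In $\cT$ put $\tq=\eps\nabla\phi-\tilde b(\phi)\bN$. By \eqref{c1},
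\[
\|\tq\|^2\ls\eps\cI,\qquad\eps^{-1}(gb,\bN\cdot(\bq-\tq))=\eps^{-1}(g(1-\eta),b^2)=O(\cI).
\]
So it suffices to bound $\eps^{-1}(gb,\bN\cdot\tq)$. For $\zeta\in H^1$ supported in $\{|s|\le\ell\}$, \eqref{modelB} and an integration by parts give
\begin{equation}\label{muid}
(\mu,\zeta)=(\tq,\nabla\zeta)-\eps^{-1}(b'\bN\cdot\tq,\zeta)-(\tilde b(\phi)\Delta s,\zeta)+\eps^{-1}(W_1(\phi),\zeta).
\end{equation}
The proof has three steps.

\medskip\noindent{\bf Step 1: three bounds involving $\mu$.} We claim that
\begin{equation}\label{three}
\|\mu\|\ls\|\nabla\mu\|+\eps^{-1/2},\qquad\frac1\eps\int_{|\eps\mu|\le2}|W_1(\phi)|\ls\cY,\qquad\frac1\eps\int_{|\eps\mu|>1}g^2b^2\ls\cY.
\end{equation}
Fix $1<\Lambda_1<\Lambda_2<\Lambda$. By \eqref{c1}, the set $\{|\phi|>\Lambda_1\}$ has measure $O(\eps\cI)$. On $\{|\phi|>1\}$ we have $\eps\nabla\phi=\bq$. Below, $c_0,c_1,c_2$ are fixed Lipschitz functions with values in $[0,1]$.

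Let $c_2=1$ on $[-\Lambda_1,\Lambda_1]$ and $c_2=0$ outside $[-\Lambda_2,\Lambda_2]$. Testing \eqref{modelB} with $c_2(\phi)$ gives
\[
|(\mu,c_2(\phi))|\ls\eps^{-1}\big(\|\bq\|^2+\|\gamma\|_{L^1}\big)\ls\eps^{-1/2}.
\]
For small $\eps$, $\int c_2(\phi)\ge|\Omega|/2$. The first bound follows from Poincar\'e's inequality.

Let $c_1=1$ on $[-2,2]$ and $c_1=0$ outside $[-3,3]$. Test \eqref{modelB} with $\phi_1c_1(\eps\mu)$, where $\phi_1=(|\phi|-\Lambda_1)_+\operatorname{sign}\phi$. Dropping the nonnegative term $\eps\int c_1\nabla\phi\cdot\nabla\phi_1$, we get
\[
\frac1\eps\int_\Omega W'(\phi)\phi_1c_1(\eps\mu)\ls\frac1\eps\big|\{|\phi|>\Lambda_1\}\big|+\eps\|\bq\|\|\nabla\mu\|\ls\cY.
\]
Since $W'(\phi)\phi_1\ge0$ and $|W_1(\phi)|\ls W'(\phi)\phi_1+\gamma^2\mathbf 1_{|\phi|>1}$, the second bound follows.

Let $\iota$ be the truncation of $\eps\mu$ to $[-1,1]$, and take $\zeta=g^2b^2\iota$ in \eqref{muid}. The left side is at least $\mathcal X=\eps^{-1}\int g^2b^2\iota^2$, and $W_1(\phi)\zeta=0$. Using $\eps\nabla b^2=2bb'(b\bN+\tq)$ and $|\nabla\iota|\le\eps|\nabla\mu|$, we obtain
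\[
\mathcal X\ls\sqrt{\mathcal X\cI}+\cI+\|\tq\|\big(\|\gamma\|+\eps\|\nabla\mu\|\big)+\|\gamma\|^2.
\]
Hence $\mathcal X\ls\cY$, which gives the third bound.

\medskip\noindent{\bf Step 2: a test function.} On $[-1,1)$ define
\[
\lambda(\tau)=\lambda_0+\int_{-1}^\tau\frac{1+\tau'}{b(\tau')}\,d\tau',\qquad U_*(\tau)=\int_{-1}^\tau\lambda,\qquad F=b\lambda+kU_*.
\]
The function $\lambda$ has only a logarithmic singularity at $1$, and we choose $\lambda_0$ so that $U_*(1)=0$. We have
\[
F'=(k+b')\lambda+1+\tau,\qquad|k+b'(\tau)|\ls1-\tau.
\]
So $F$ and $(1-\tau)U_*$ extend to $C^1$ functions on $[-1,1]$, and $F(\pm1)=0$.

On each normal segment $-\ell<s<\ell$, let $U$ solve
\[
\eps\partial_sU+kU=F(\hat\phi),\qquad U|_{s=-\ell}=0,
\]
and put $Z=\eps\partial_sU=F(\hat\phi)-kU$. Then $U$ is a convolution in $s$ of $F(\hat\phi)$ with a kernel of $L^1$ norm $1/k$, and $\nabla_y$ commutes with this convolution. On $\{|s|<\ell\}$ it follows that
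\begin{equation}\label{UZ}
|U|+|Z|\ls1,\qquad\|U\|+\|Z\|\ls\|\gamma\|\ls\sqrt\eps,\qquad\eps\|\nabla_yZ\|\ls\|\bq\|\ls\sqrt{\eps\cI}.
\end{equation}
Let $Q=(1-\hat\phi)(U-U_*(\hat\phi))$, which is bounded. Using $\eps\partial_s\hat\phi=b+q_0$ and the formulas for $F$ and $F'$, we compute
\begin{align}
\eps\partial_sQ+\Big(k+\frac b{1-\hat\phi}\Big)Q&=-q_0\big(U-U_*(\hat\phi)+(1-\hat\phi)\lambda(\hat\phi)\big),\label{Q}\\
\eps\partial_sZ-b'Z-(1+\hat\phi)b&=F'(\hat\phi)q_0+k(k+b')\big(U-U_*(\hat\phi)\big).\label{Zeq}
\end{align}
Here $b/(1-\tau)\ge0$ and $(1-\tau)\lambda$ are extended to $\tau=1$ by continuity.

The right side of \eqref{Q} is $O(|q_0|)$. Multiplying by $g^2Q$ and integrating over $|s|<\ell$ gives $\|gQ\|\ls\|q_0\|+\eps$. The right side of \eqref{Zeq} is $O(|q_0|+|Q|)$. Together with \eqref{UZ} and \eqref{c1}, this shows that $\mathbf r=\eps\nabla Z-b'Z\bN-(1+\hat\phi)b\bN$ satisfies
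\begin{equation}\label{res}
\|g\mathbf r\|\ls\sqrt{\eps\cI}+\eps.
\end{equation}

\noindent{\bf Step 3: conclusion.} Let $c_0=1$ on $[-1,1]$ and $c_0=0$ outside $[-2,2]$, and write $c=c_0(\eps\mu)$. With $\zeta=gcZ$, \eqref{muid} becomes
\[
\frac1\eps\big(gc(1+\hat\phi)b,\bN\cdot\tq\big)=(\mu c,gZ)-(\tq,Z\nabla(gc))-\frac1\eps(c\,\tq,g\mathbf r)+(\tilde b(\phi)\Delta s,\zeta)-\frac1\eps(W_1(\phi),\zeta).
\]
Since $Z=\eps\bN\cdot\nabla U$ and $|\nabla(\mu c)|\ls|\nabla\mu|$, the first term on the right satisfies
\[
|(\mu c,gZ)|=\eps\big|(\dv(\mu cg\bN),U)\big|\ls\eps^{3/2}\big(\|\nabla\mu\|+\|\mu\|\big)\ls\cY,
\]
by \eqref{UZ} and \eqref{three}. The second term is $O(\|\tq\|(\|Z\|+\eps\|\nabla\mu\|))=O(\cY)$. The third is $O(\cY)$ by \eqref{res}, the fourth is $O(\|\gamma\|\|Z\|)=O(\eps)$, and the fifth is $O(\cY)$ by \eqref{three}.

The factor $c$ on the left may be dropped, because
\[
\frac1\eps\int_{\cT}(1-c)|g|\,b\,|\tq|\ls\cI+\frac1\eps\int_{|\eps\mu|>1}g^2b^2\ls\cY.
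\]
Thus $\eps^{-1}(g(1+\hat\phi)b,\bN\cdot\tq)=O(\cY)$. As $W$ is even, the substitution $(\phi,\mu,s)\mapsto(-\phi,-\mu,-s)$ leaves $b$ and $\bN\cdot\tq$ unchanged. It gives the same bound with $1-\hat\phi$ in place of $1+\hat\phi$. Adding the two bounds proves Lemma \ref{lem:stretch}.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{ADG} H. Abels, D. Depner and H. Garcke, Existence of weak solutions for a diffuse interface model for two-phase flows of incompressible fluids with different densities, J. Math. Fluid Mech., 15 (2013), pp. 453--480.
\bibitem{AFLM} H. Abels, M. Fei, Y. Liu and M. Moser, Higher order convergence for the sharp interface limit of 3D Navier-Stokes/Allen-Cahn systems, arXiv:2606.30532.
\bibitem{AFeM} H. Abels, M. Fei and M. Moser, Sharp interface limit for a Navier-Stokes/Allen-Cahn system in the case of a vanishing mobility, arXiv:2304.12096.
\bibitem{AFiM} H. Abels, J. Fischer and M. Moser, Approximation of classical two-phase flows of viscous incompressible fluids by a Navier-Stokes/Allen-Cahn system, arXiv:2311.02997.
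\bibitem{AGG} H. Abels, H. Garcke and G. Gr\"un, Thermodynamically consistent, frame indifferent diffuse interface models for incompressible two-phase flows with different densities, Math. Models Methods Appl. Sci., 22 (2012), 1150013.
\bibitem{AL} H. Abels and D. Lengeler, On sharp interface limits for diffuse interface models for two-phase flows, Interfaces Free Bound., 16 (2014), pp. 395--418.
\bibitem{AM} H. Abels and A. Marquardt, Sharp interface limit of a Stokes/Cahn-Hilliard system, Part I: Convergence result, Interfaces Free Bound., 23 (2021).
\bibitem{DSB} T. H. B. Demont, S. K. F. Stoter and E. H. van Brummelen, Numerical investigation of the sharp-interface limit of the Navier-Stokes-Cahn-Hilliard equations, arXiv:2301.01665.
\bibitem{FH} J. Fischer and S. Hensel, Weak-strong uniqueness for the Navier-Stokes equation for two fluids with surface tension, Arch. Ration. Mech. Anal., 236 (2020), pp. 967--1087.
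\bibitem{FLS} J. Fischer, T. Laux and T. M. Simon, Convergence rates of the Allen-Cahn equation to mean curvature flow: A short proof based on relative entropies, SIAM J. Math. Anal., 52 (2020), pp. 6222--6233.
\bibitem{GLL} H. Gao, X. Li and X. Li, Optimal error estimates with polynomial dependence on $\epsilon^{-1}$ for mixed finite element methods of the Cahn-Hilliard-Navier-Stokes system, arXiv:2611.06174.
\bibitem{HL} S. Hensel and Y. Liu, The sharp interface limit of a Navier-Stokes/Allen-Cahn system with constant mobility: Convergence rates by a relative energy approach, arXiv:2201.09423.
\bibitem{HH} P. C. Hohenberg and B. I. Halperin, Theory of dynamic critical phenomena, Rev. Mod. Phys., 49 (1977), pp. 435--479.
\bibitem{Jac} D. Jacqmin, Calculation of two-phase Navier-Stokes flows using phase-field modeling, J. Comput. Phys., 155 (1999), pp. 96--127.
\bibitem{KPW} M. K\"ohne, J. Pr\"uss and M. Wilke, Qualitative behaviour of solutions for the two-phase Navier-Stokes equations with surface tension, Math. Ann., 356 (2013), pp. 737--792.
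\bibitem{LS} X. Li and J. Shen, On fully decoupled MSAV schemes for the Cahn-Hilliard-Navier-Stokes model of two-phase incompressible flows, Math. Models Methods Appl. Sci., 32 (2022), pp. 457--495.
\bibitem{Mag} F. Magaletti, F. Picano, M. Chinappi, L. Marino and C. M. Casciola, The sharp-interface limit of the Cahn-Hilliard/Navier-Stokes model for binary fluids, J. Fluid Mech., 714 (2013), pp. 95--126.
\end{thebibliography}
\end{document}
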